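# The Smoothed Complexity of Equilibrium Selection and Lemke-Howson Solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Lemke-Howson algorithm needs $2^{n^{1-o(1)}}$ pivots on some $n\times n$ games, even after every payoff is perturbed by independent random noise of small constant magnitude. The bound is unconditional, holds for all $2n$ initial labels at once, and nearly matches the worst-case upper bound $2^{O(n)}$. On such perturbed games it is also PSPACE-hard to compute any Lemke-Howson solution, or the equilibrium that the Harsanyi-Selten tracing procedure selects from the uniform prior. The proof forces each of these paths to carry out a fault-tolerant computation whose memory is nearly as large as the number of strategies.

## 1 Introduction

Spielman and Teng [18] explained the practical success of the simplex method by showing that its bad instances are fragile. After a slight random perturbation of any linear program, the shadow-vertex rule takes polynomially many pivots in expectation. For two-player games, the counterpart of the simplex method is the Lemke-Howson algorithm [11]. The *smoothed Lemke-Howson conjecture* says that this algorithm too takes expected time polynomial in the size of the game and the inverse magnitude of the noise. Chen, Deng and Teng [4] report that this was the question raised most often at talks on smoothed analysis.

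Two lines of work bear on the conjecture. The first concerns the algorithm itself, in the worst case. Savani and von Stengel [16] constructed games in which all Lemke-Howson paths are exponentially long. Goldberg, Papadimitriou and Savani [8] proved that finding the end of any of these paths is PSPACE-complete. They proved the same for the tracing procedure, on which Harsanyi and Selten [10] base their theory of equilibrium selection. Both constructions use finely tuned payoffs, although [8] sketches how to tolerate inverse polynomial errors in some of its reductions.

The second line concerns all algorithms, and relies on a complexity assumption. Chen, Deng and Teng [4] showed that finding an equilibrium remains PPAD-hard under inverse polynomial noise, so the conjecture is false unless PPAD has randomized polynomial-time algorithms. Boodaghians, Brakensiek, Hopkins and Rubinstein [3] extended this to bounded noise of small constant magnitude. These results give no unconditional bound on the number of pivots. Their reductions lose a polynomial in the size of the game, so they leave room for noise to shorten the paths drastically. Nor do they say whether equilibrium *selection* keeps its PSPACE-hardness when the payoffs are noisy.

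**Our results.** We show that constant noise removes almost none of the worst-case complexity. There is an absolute constant $\sigma_0>0$ such that, for every $\varepsilon>0$, the following hold for games with payoffs in $[-1,1]$ and independent mean-zero noise in $[-\sigma_0,\sigma_0]$.

- For all large $n$ there is an $n\times n$ game for which, with high probability over the noise, every Lemke-Howson path has at least $2^{n^{1-\varepsilon}}$ pivots. This refutes the smoothed Lemke-Howson conjecture with no assumption. No game requires more than $16^n$ pivots.
- It is PSPACE-hard, under randomized reductions, to compute any Lemke-Howson solution of a perturbed game.
- Both statements hold for the linear tracing procedure, started from the uniform prior or from the dominant-strategy game used in [8].

The same bounds hold for Gaussian noise with standard deviation of order $1/\sqrt{\log n}$.

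Our reduction is almost linear in size, and this has a consequence for all algorithms. Using a recent preprint on the PCP conjecture for PPAD [14], we show that finding *any* equilibrium of a perturbed game takes time $2^{n^{1-o(1)}}$ under the randomized exponential time hypothesis for PPAD. Only this last result depends on [14].

**Outline of the paper.** Section 2 gives definitions and describes the approach. Section 3 constructs a fault-tolerant fixpoint homotopy. Section 4 proves three facts about random matrices, which Section 5 uses to embed that homotopy in a perturbed game. Section 6 derives the main result, Theorem 3. Section 7 treats arbitrary algorithms.

## 2 Preliminaries

### 2.1 Perturbations and paths

In an $n\times n$ game $(A,B)$, mixed strategies $x,y$ give payoff $x^TAy$ to the row player and $x^TBy$ to the column player. We write $x(D)$ for the probability that $x$ gives to a set $D$.

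**Definition 1.** A *$\sigma$-noise* is a pair $(N,N')$ of random $n\times n$ matrices, each with independent mean-zero entries in $[-\sigma,\sigma]$. It perturbs a game $(\bar A,\bar B)$ to $(A,B)=(\bar A+N,\bar B+N')$.

We consider three kinds of continuous paths of strategy profiles. Each ends at a Nash equilibrium of $(A,B)$.

1. A *Lemke-Howson path* is specified by a dropped label, which is a pure strategy of either player. We use only the following standard facts [19]. At the start, the dropped strategy has probability 1. Throughout the path, every other strategy in use is a best response. Each pivot moves the profile along a line segment. Degeneracy may be resolved lexicographically, and no pair of bases is repeated, so there are at most $\binom{2n}{n}^2\le 16^n$ pivots.

2. A *dominant-strategy tracing path* [8] is a path of equilibria of the games $(1-t)\mathcal G_0+t(A,B)$. Here $\mathcal G_0$ pays each player 1 for the first strategy and 0 for the others.

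3. A *uniform-prior tracing path* [10] is a path of equilibria of the games in which the players' payoff vectors are
$$tAy+(1-t)A\mathbf 1/n\qquad\text{and}\qquad tB^Tx+(1-t)B^T\mathbf 1/n.$$
The algorithm of van den Elzen and Talman [7], started from the uniform profile, follows such a path.

In the last two cases $t$ moves continuously in $[0,1]$ from 0 to 1, not necessarily monotonically.

### 2.2 Other End of This Line

An instance of OEOTL consists of circuits $S$ and $P$ on bit strings. They define a graph with an arc from $v$ to $w\ne v$ when $S(v)=w$ and $P(w)=v$. The all-zero string, called the source, has an outgoing arc and no incoming arc. The task is to find the last vertex of the path that leaves the source. The problem END OF THE LINE, which defines PPAD, accepts any end of any path other than the source.

**Theorem 1** ([15]; see [8]). *OEOTL is PSPACE-complete.*

### 2.3 Our Approach

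Noise averages out against a strategy that is spread over many actions. Even against the uniform strategy, however, it changes payoffs by about $n^{-1/2}$. The usual reductions [4, 6] give each of $m$ gates incentives of order at most $1/m$, so they cannot accommodate more than about $\sqrt n$ gates. We instead let the opponent test random signed sums of all the gate equations. This accommodates almost $n$ gates. It controls only their total error, so almost $n$ of them may be completely wrong, and the wrong ones may change along the path. We therefore compute on encoded data, following Spielman's method for fault-tolerant computation [17].

We must also control concentrated strategies, since a Lemke-Howson path starts at a pure profile. As in [3], we use a random zero-sum game. We give it a larger amplitude on a set of slightly costly *detector* strategies, which are attractive only against a concentrated opponent. Detectors are rarely played in equilibrium. Conversely, when the detectors and the dropped strategy have small probability, both players must be spread out.

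We look at the last moment when one of these probabilities is large. At that moment the detectors' probability resets the computation, and the rest of the path must run it to completion. The idea of isolating such a suffix by continuity comes from [8].

## 3 A Fault-Tolerant Homotopy

### 3.1 Definitions and notation

Write $[w]=\min(1,\max(0,w))$, applied to vectors coordinatewise.

**Definition 2.** An *$(m,K)$-network* is a map
$$f(z,\rho)=[Wz+b+\rho b'],\qquad z\in[0,1]^m,\ \rho\ge0,$$
with rational coefficients. Every row and column of $W$ has $\ell_1$-norm at most $K$, and the entries of $b$ and $b'$ are at most $K$ in absolute value. The coordinates are called *gates*. Gate $i$ has *value* $z_i$ and *target* $f_i(z,\rho)$.

A pair $(z,\rho)$ is *consistent* if $\|z-f(z,\rho)\|_1\le m/K^2$. A *run* is a continuous path of consistent pairs that starts with $\rho\ge0.9$ and ends with $\rho\le0.1$.

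**Theorem 2.** *There is an absolute integer $a\ge2$ with the following property. Fix $d\ge2$, let $\ell$ be a sufficiently large power of two, and put $s=(\ell/2)^d$. Given an OEOTL instance of size at most $\ell$, one can construct in time polynomial in $\ell$ an $(\ell^{d+a},\ell^a)$-network such that:*

*(i) the solution of the instance can be computed in polynomial time from the last point of any run;*

*(ii) if $z$ moves piecewise linearly along a run, it has at least $2^{s-1}$ pieces.*

The rest of this section proves Theorem 2. Call a gate *faulty* if its value and target differ by more than $1/8$. A consistent pair has total error at most $\ell^{d-2}$, and hence at most $8\ell^{d-2}$ faulty gates.

### 3.2 A reversible machine

A homotopy path can move backwards, so we need a computation that can be undone step by step. A configuration consists of a control word $q$ of $O(\ell)$ bits and a memory $M_0,\dots,M_{s-1}\in\{0,1\}$. The machine starts with control $(\mathrm{down},s)$ and zero memory, and moves as follows.

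- From $(\mathrm{down},p)$, go to $(\mathrm{down},p-1)$, or to $(\mathrm{up},0)$ if $p=0$.
- From $(\mathrm{up},p)$ with $p<s$: if $M_p=1$, clear it and go to $(\mathrm{up},p+1)$; otherwise set it and go to $(\mathrm{down},p)$.
- From $(\mathrm{up},s)$, go to $(\mathrm{walk},\text{source})$.
- From $(\mathrm{walk},v)$, go to $(\mathrm{walk},S(v))$, or halt if $v$ has no outgoing arc.

The machine counts through all memory contents and then follows the line. Its configurations $Q_0,\dots,Q_T$ satisfy $T\ge2^s$, and the control of $Q_T$ contains the solution.

The following rules lead from $Q_j$ to $Q_{j-1}$. The first is correct because a downward sweep begins at the lowest 1, or at $s$, and then passes only zeros.

- From $(\mathrm{down},p)$: if $M_p=1$, clear it and go to $(\mathrm{up},p)$; otherwise go to $(\mathrm{down},p+1)$.
- From $(\mathrm{up},p)$ with $p>0$, set $M_{p-1}$ and go to $(\mathrm{up},p-1)$. From $(\mathrm{up},0)$, go to $(\mathrm{down},0)$.
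- From $(\mathrm{walk},v)$, go to $(\mathrm{walk},P(v))$, or to $(\mathrm{up},s)$ if $v$ is the source.

We also allow an *idle* move, which changes nothing. Each of the three kinds of move computes an address from $q$, reads that cell, and updates $q$ and that cell. We append two flag bits to the control: *first* is 1 only in $Q_0$, and *last* is 1 only in $Q_T$. Both are computable from the rest of the control.

### 3.3 Implementing moves with faulty gates

Let $\mathbb F$ be the field with $\ell$ elements. Fix a subset $\mathbb F_0$ of size $\ell/2$, and identify addresses with points $p=(p_1,\dots,p_d)$ of $\mathbb F_0^d$. The memory extends uniquely to a polynomial $\hat M$ on $\mathbb F^d$ of degree less than $\ell/2$ in each variable. The *encoding* of a configuration is the array indexed by $u\in\mathbb F^d$ whose symbol at $u$ is the bit string $(q,\hat M(u))$.

A number in $[0,1]$ *shows* a bit if it is within $1/4$ of that bit. A tuple of numbers shows a symbol if it does so bit by bit. A wrong value may show neither bit. The next lemma deals with this by a version of the averaging technique of [4, 6].

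**Lemma 1.** *For a Boolean circuit with at most $Y$ inputs and gates, there is a set of $O(Y^2)$ network gates with coefficients $O(Y)$, called a* unit, *with the following property. Suppose that none of its gates is faulty, and that an output of the circuit takes the same value on every Boolean input that agrees with the bits shown by the unit's inputs. Then the target of the corresponding output gate is exactly that value.*

*Proof.* Divide $[1/4,3/4]$ into $10Y$ equal intervals with left endpoints $t_j$, and make one copy of the circuit for each. Copy $j$ reads each input $w$ through the gate $[20Y(w-t_j)]$, and computes NAND by $[6-4w-4w']$. An output gate of the unit has target $[2\bar w-1/2]$, where $\bar w$ is the average of that output over the copies.

Each input lies in the interior of at most one interval. So in at least 90% of the copies, the input gates have Boolean targets that agree with all shown bits. By induction, every gate of such a copy is within $1/8$ of its Boolean value. Hence $\bar w$ is within $1/8+1/10<1/4$ of the correct bit. ∎

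For each kind of move we build a *move circuit* from units. Its input is an array of symbols. It duplicates the field element of each symbol and then makes $d$ passes. On a correct input, the array after pass $i$ will have at $u$ the symbol
$$\bigl(q,\ \hat M(u),\ \hat M(p_1,\dots,p_i,u_{i+1},\dots,u_d)\bigr),\tag{1}$$
where $p$ is the address that the move reads.

Pass $i$ has one unit for each line parallel to the $i$th axis. The unit recovers $q$ by majority and computes $p$. Along the line, each of the other two components is a Reed-Solomon codeword of length $\ell$ and dimension $\ell/2$. The unit decodes both and evaluates the last one at $p_i$. This gives (1) on the whole line, provided that fewer than $\ell/4$ of the input symbols are wrong.

After pass $d$, every symbol contains $q$ and $M_p$. A final unit at each point $u$ computes the new control. It updates $\hat M(u)$ by adding the change in $M_p$ times the value at $u$ of the Lagrange polynomial of $p$. For large $\ell$, all units have size $\ell^{O(1)}$, with an absolute constant in the exponent.

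**Lemma 2.** *At a consistent pair, suppose that the input of a move circuit shows the encoding of $Q_j$ at all but $\ell^{d-1/2}$ points, and that the move leads to $Q_{j'}$, where $0\le j,j'\le T$. Then its output shows the encoding of $Q_{j'}$ at all but $O_d(\ell^{d-1})$ points.*

*Proof.* Let $X_0$ be the set of wrong input points, and let $Y_0=\emptyset$. Among the lines of pass $i$, let $X_i$ be the union of those with at least $\ell/8$ points in $X_{i-1}$. Let $Y_i$ be the union of those that have at least $\ell/8$ points in $Y_{i-1}$ or whose unit contains a faulty gate. By Lemma 1 and induction, the array after pass $i$ shows (1) outside $X_i\cup Y_i$. Also
$$|X_i|\le8|X_{i-1}|,\qquad |Y_i|\le8|Y_{i-1}|+8\ell^{d-1}.$$

By induction, membership in $X_i$ does not depend on the first $i$ coordinates. So $X_d$ is empty or all of $\mathbb F^d$. Since $|X_d|\le8^d\ell^{d-1/2}<\ell^d$, it is empty. Finally $|Y_d|=O_d(\ell^{d-1})$, and faults in the final units spoil at most $8\ell^{d-2}$ more points. ∎

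### 3.4 The registers and the clock

The network has three *registers*, indexed modulo 3. Each is an array of symbols indexed by $\mathbb F^d$. Register $j$ feeds a backward, an idle and a forward move circuit, whose outputs it *offers* to registers $j-1$, $j$ and $j+1$ respectively.

Each symbol of a register is the output of a unit that selects among the three offers, using signals $\chi_*,\chi_0,\chi_1,\chi_2$. If $\chi_*=1$, the unit outputs the corresponding symbol of the encoding of $Q_0$. Otherwise it outputs the offer of the first register $j$ with $\chi_j=1$, or zeros if there is none.

The signals come from a *clock* $\zeta\in[-1,1]^2$, viewed as a complex number. Put $E(\theta)=\exp(2\pi\mathrm i\theta/3)$. For $|\zeta|\ge1/2$ write $\zeta=|\zeta|E(\theta)$, and let $|\theta-j|_3$ denote distance modulo 3. Fix continuous functions as follows, interpolating linearly where no value is given.

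- $\chi_*=[10\rho-8]$.
- $\chi_j$ is 1 if $|\theta-j|_3\le0.5$, and 0 if $|\theta-j|_3\ge0.6$.
- $\mu$ is $0.1$ if $\rho\le0.1$, and $-0.1$ if $\rho\ge0.5$.
- $\psi(\theta)$ has period 3. It equals $-\theta$ on $[-0.1,0.1]$ and $-0.1$ on $[0.1,2.5]$.
- $\nu(w)$ is 1 if $w\le0.2$, and 0 if $w\ge0.5$.

Let $\omega_*=[2\bar w-1/2]$, where $\bar w$ is the average of the *first* flags in register 0. Define $\omega_j$ in the same way from the *last* flags in register $j$, and put $\omega=\sum_{j=0}^2\nu(|\theta-j|_3)\,\omega_j$. The *drive* and the desired position of the clock are
$$g=(1-\omega)\bigl((1-\omega_*)\mu+\omega_*\max(\mu,\psi(\theta))\bigr)-0.1\,\omega,$$
$$\zeta^\dagger=\chi_*+(1-\chi_*)E(\theta+g).$$
Thus small $\rho$ drives the clock forwards and large $\rho$ drives it backwards. The flags stop it at the two ends of the computation.

Extend $\zeta^\dagger$ and the signals continuously to $|\zeta|<1/2$, keeping their ranges in $[-1,1]^2$ and $[0,1]$. They are then fixed continuous functions of $\zeta$, $[\rho]$ and four flag averages, on a compact box. Cybenko's theorem [5] implies that every continuous function on a box is a uniform limit of linear combinations of truncated affine functions. So a constant number of gates with rational coefficients compute the signals, and the two coordinates of $\zeta^\dagger$ rescaled to $[0,1]$, to within $10^{-4}$.

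We make $\ell^d$ copies of each of these gates, and let every reader use the average of the copies. The clock $\zeta$ is defined by rescaling the averages of the two gates that compute $\zeta^\dagger$. In particular, $\zeta$ is an affine function of $z$. At a consistent pair each average is within $\ell^{-2}$ of the common target of its copies. Hence
$$|\zeta-\zeta^\dagger|\le10^{-3},\tag{2}$$
and each signal is also computed to within $10^{-3}$.

The network has $\ell^{d+O(1)}$ gates, and the rows of $W$ have norm $\ell^{O(1)}$. A gate in a unit is read directly by $\ell^{O(1)}$ gates. A gate that enters an average contributes a coefficient $\ell^{O(1)-d}$ to each of at most $\ell^{d+O(1)}$ readers. So the columns of $W$ also have norm $\ell^{O(1)}$. This determines $a$. We pad the network with constant gates.

### 3.5 Following a run

A register *holds* $Q$ if, at all but $\ell^{d-1/2}$ points, its values are within $1/8$ of the bits of the encoding of $Q$.

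*Proof of Theorem 2.* Cut a run into finitely many intervals, on each of which $\rho$ and every coordinate of $z$ vary by at most $10^{-3}$. We prove by induction that the clock has a continuous real angle $\theta$, and that the following hold at every cut point.

1. $\bigl||\zeta|-1\bigr|\le0.01$.
2. $-0.01\le\theta\le T-0.2$.
3. If $\rho\ge0.5$, then $|\theta|\le0.01$.
4. For every integer $j$ with $|\theta-j|\le0.7$, register $j$ holds $Q_j$.

At the start $\chi_*=1$, so $\zeta^\dagger=1$. All four statements follow from (2) and Lemma 1, on choosing $\theta$ near 0.

Now pass to the next cut point. The clock moves by at most $0.003$, so it avoids zero and $\theta$ changes by at most $0.01$. The new angle lies in $[-0.02,T-0.19]$. If $\chi_*>0$ at the new point, then statement 3 at the old point gives $|\theta|\le0.02$.

We first prove statement 4 at the new point. Some signal $\chi_j$ shows 1. Any of $\chi_0,\chi_1,\chi_2$ that does not show 0 belongs to an integer $j$ with $|\theta-j|<0.6$. That register held $Q_j$ at the old point, so it still shows the encoding of $Q_j$ at all but $\ell^{d-1/2}$ points.

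Let $|\theta-j'|\le0.7$. Then $|j-j'|\le1$ and $0\le j,j'\le T$. By Lemma 2, every offer that register $j'$ might select shows $Q_{j'}$ at all but $O_d(\ell^{d-1})$ points. If $\chi_*>0$, then $j'=0$, so the reset value is correct too. By Lemma 1, register $j'$ holds $Q_{j'}$.

Statement 4 implies that every one of $\omega_*,\omega_0,\omega_1,\omega_2$ that affects $g$ equals the intended flag exactly. Thus
$$g=\begin{cases}\max(\mu,-\theta),&|\theta|\le0.1,\\ (1-\nu(T-\theta))\,\mu-0.1\,\nu(T-\theta),&0.1\le\theta\le T.\end{cases}\tag{3}$$
If $\chi_*>0$, then $\mu=-0.1$ and $g=-\theta$. So $\zeta^\dagger=E(\theta+g)$ in all cases. Now (2) gives statement 1, and also $|g|\le0.01$.

By (3), $\theta<-0.01$ would give $g>0.01$, and $\theta>T-0.2$ would give $g=-0.1$. This proves statement 2. If $\rho\ge0.5$, then (3) reads $g=-\min(\theta,0.1)$, which proves statement 3. The induction is complete.

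At the end of the run $\mu=0.1$, so (3) and $|g|\le0.01$ force $\theta>T-0.5$. Register $T$ therefore holds $Q_T$, and a majority vote recovers the solution. This proves (i).

While $z$ moves along a segment, $\zeta$ moves along a segment that avoids zero, so $\theta$ changes by less than $3/2$. The total change in $\theta$ exceeds $T-1\ge2^s-1$. This proves (ii). ∎

## 4 Random Matrices and Concentrated Strategies

We need a measure of concentration that bounds the effect of noise from above and an opponent's possible gain from below. The two bounds must agree up to a constant factor.

**Notation.** For $1\le k\le n$, let $L_k=\ln(en/k)$ and $\phi_k=\sqrt{L_k/k}$. For $v\in\mathbb R^n$, define the norm
$$\|v\|_{(k)}=\min_{v=v'+v''}\Bigl(\|v'\|_1/\phi_k+\sqrt k\,\|v''\|_2\Bigr).$$

Informally, a strategy of norm at most 1 is spread over at least $k$ actions, apart from probability $\phi_k$. The minimum is attained with $|v'_i|+|v''_i|=|v_i|$ for all $i$. The norm is nondecreasing in $k$ and in each $|v_i|$. It satisfies $\|v\|_{(1)}\le\|v\|_1$ and $\|v\|_\infty\le\phi_k\|v\|_{(k)}$. We pad smaller vectors and matrices with zeros.

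A $k\times k$ matrix with independent mean-zero entries in $[-1,1]$ has operator norm $O(\sqrt k+t)$ except with probability $2e^{-t^2}$ [20, Theorem 4.4.5]. An $n\times n$ matrix has at most $e^{2kL_k}$ submatrices of that size, and $kL_k\ge\ln(en)$. Taking $t^2=6kL_k$, we obtain an absolute constant $C_0$ such that an $n\times n$ matrix of this kind satisfies the next definition with probability at least $1-n^{-3}$.

**Definition 3.** A matrix is *tame* if its entries lie in $[-1,1]$ and, for every $k$, all its $k\times k$ submatrices have operator norm at most $C_0\sqrt{kL_k}$.

**Lemma 3.** *Let $X$ be tame and let $\|u\|_{(k)}\le1$.*

*(a) If $\|v\|_{(k)}\le1$ and $\|u\|_1,\|v\|_1\le b\le1$, then $|u^TXv|=O(\sqrt b\,\phi_k)$.*

*(b) If $\|u\|_1\le1$, then $|u^TXv|=O(\phi_k\|v\|_1+\sqrt{L_1}\,\|v\|_2)$ for every $v$.*

*Proof.* (a) If $b^2k<1$, the trivial bound $b^2\le b\phi_k$ suffices. Otherwise take minimizing decompositions of $u$ and $v$. The terms involving $u'$ or $v'$ contribute at most $2b\phi_k$.

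Let $j=\lceil b^2k\rceil$. Sort the entries of $u''$ by decreasing magnitude and cut them into blocks of size $j$. The $\ell_2$-norm of each block after the first is at most $j^{-1/2}$ times the $\ell_1$-norm of the previous block. So the $\ell_2$-norms of the blocks sum to at most $k^{-1/2}+bj^{-1/2}\le2k^{-1/2}$. The same holds for $v''$. Since $j\le2b^2k$ and $L_j\le L_k+2\ln(1/b)\le2L_k/b$,
$$|u''^TXv''|\le\frac4k\,C_0\sqrt{jL_j}\le8C_0\sqrt b\,\phi_k.$$

(b) For $v\ne0$, apply (a) to $u$ and $v/\|v\|_1$, with $b=1$ and with $\min(k,\lfloor\|v\|_1^2/\|v\|_2^2\rfloor)$ in place of $k$. ∎

The converse bound is related to the anti-concentration argument of [3] and to results on random polytopes [12]. We use the following theorem of Montgomery-Smith [13]. Put $\mathcal K(v,t)=\min_{v=v'+v''}(\|v'\|_1+t\|v''\|_2)$. There is an absolute constant $c\ge1$ such that, for $v\ne0$, $t>0$ and independent uniform signs $\epsilon_i$,
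$$\Pr\Bigl[\sum_i\epsilon_iv_i\ge\mathcal K(v,t)/c\Bigr]\ge e^{-ct^2}/c.\tag{4}$$

**Lemma 4.** *There is an absolute constant $c_0>0$ with the following property. Fix $\gamma>0$. Let $G$ be an $n\times n$ matrix of independent uniform signs, and let $D$ be a fixed set of at least $n/4$ rows. With probability $1-o(1)$, for every $k\le n^{1-\gamma}$ and every $v$ with $\|v\|_1\le1<\|v\|_{(k)}$, there is a probability vector $\pi$ on $D$ with*
$$\|\pi\|_{(k)}\le1\qquad\text{and}\qquad\pi^TGv\ge c_0\phi_k.$$

*Proof.* Let $j=\lceil k(n/k)^{1/4}\rceil$. Form $w$ by keeping the $j$ entries of $v$ of largest magnitude and rounding them towards zero to multiples of $n^{-2}$. Then $\|v-w\|_1\le1$ and $\|v-w\|_\infty\le1/j$, so $\|v-w\|_2\le j^{-1/2}$. For large $n$ it follows that $\|w\|_{(k)}\ge1/2$, which means that $\mathcal K(w,\sqrt{L_k})\ge\phi_k/2$.

Fix such a $w$, and apply (4) with $t^2=L_k/(4c)$. Put $c_0=1/(8c^{3/2})$. Each row satisfies $(Gw)_i\ge2c_0\phi_k$ with probability at least $e^{-L_k/4}/c$. The expected number of such rows in $D$ is therefore
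$$\Omega\bigl(n(k/n)^{1/4}\bigr)=\Omega\bigl(j\sqrt{n/k}\bigr)=\Omega(jn^{\gamma/2}).$$
By the Chernoff bound there are at least $j$ of them, except with probability $\exp(-\Omega(jn^{\gamma/2}))$. There are at most $(3n^3)^j$ choices of $w$, so a union bound covers all $w$ and $k$. We may also assume that $G$ is tame.

Let $\pi$ be uniform on $j$ such rows. Both $\pi$ and $v-w$ have $(j)$-norm at most 1. Lemma 3(a) gives $|\pi^TG(v-w)|=O(\phi_j)=o(\phi_k)$, and the claim follows. ∎

The last fact is a standard embedding of $\ell_2$ into $\ell_1$.

**Lemma 5.** *Fix $\gamma>0$. Let $n'=\lfloor n/16\rfloor$ and $2m\le n^{1-\gamma}$. With probability $1-o(1)$, an $n'\times2m$ matrix $H$ of independent uniform signs satisfies $\|Hv\|_1\ge n'\|v\|_2/20$ for all $v$.*

*Proof.* For a fixed unit vector $v$, the variable $(Hv)_i$ has second moment 1 and fourth moment at most 3. The Paley-Zygmund inequality gives $\Pr[|(Hv)_i|\ge1/2]\ge3/16$. So $\|Hv\|_1\ge n'/16$ except with probability $e^{-\Omega(n)}$. Take a union bound over a $(1/n)$-net of the unit sphere, of size at most $(3n)^{2m}$. Passing to the nearest point of the net changes $\|Hv\|_1$ by at most $n'\sqrt{2m}/n=o(n')$. ∎

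## 5 From Networks to Perturbed Two-Player Games

Fix $\gamma>0$, and take an $(m,K)$-network with $K$ an integer and
$$n^\gamma\le K,\qquad K^{18}m\le n.\tag{5}$$
Let $\alpha>0$ be a sufficiently small absolute rational constant. Put
$$\beta=\alpha^4,\qquad\lambda=\alpha^6,\qquad\delta=\lambda^2,\qquad\sigma=\lambda^3,\qquad k_0=K^{17}m,$$
and choose a rational $\tau$ with $\alpha\phi_{k_0}\le\tau\le2\alpha\phi_{k_0}$. Note that $k_0\le n^{1-\gamma}$ and $\phi_{k_0}=o(1)$.

Throughout this section $n$ is large. Constants in $O(\cdot)$ are absolute, and in particular do not depend on $\alpha$. Terms written $o(\cdot)$ may depend on $\alpha$ and $\gamma$, but are uniform in everything else.

### 5.1 The game

**The strategies.** The row player has a set $D$ of $\lceil n/4\rceil$ *detectors*, and $6m$ blocks of $\lfloor n/(24m)\rfloor$ rows each. The column player has a set $D'$ of $\lceil n/4\rceil$ detectors, two families of $2n'$ *checkers*, and a set $J$ of $\lfloor n/8\rfloor$ *dummies*. The dummies are needed only for the uniform prior. The remaining strategies, at least $n/3$ for each player, are *idle*.

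Let $\Lambda=K^2m$. Given $x$, multiply the probabilities of the $6m$ blocks by $\Lambda$, and arrange the results as six vectors
$$z,\ \bar z,\ r,\ \bar r,\ e^+,\ e^-\in\mathbb R_{\ge0}^m.$$
The vector $z$ represents the gates, and $e^\pm$ represent the amounts removed by truncation. The vector $r$ reports whether the column detectors are in use. Define
$$\rho=\mathbf 1^Tr/m+x(D)/\beta,\qquad w=Wz+b+\rho b',$$
$$\Delta_1=(z+\bar z-\mathbf 1,\ r+\bar r-\mathbf 1),\qquad\Delta_2=z+e^+-e^--w.$$
These are affine functions of $x$, and $\|\Delta_1\|_1\le2\Lambda$ and $\|\Delta_2\|_1\le4K\Lambda$.

The checkers of each family are indexed by a sign and a row of a matrix $H$ as in Lemma 5. Given $y$, define $\eta_1,\eta_2\in\mathbb R^{n'}$, one for each family, by subtracting the probability of each negative checker from that of its positive partner.

**The payoffs.** The part of the game that simulates the network is
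$$U(x,y)=-\frac1\Lambda\Bigl(K^{-1}\eta_1^TH\Delta_1+K^{-3}\eta_2^TH(z+e^+-e^-)+\frac{\mathrm{cost}(x,y)}{K^4\sqrt m}\Bigr),$$
$$V(x,y)=\frac1\Lambda\Bigl(K^{-1}\eta_1^TH\Delta_1+K^{-3}\eta_2^TH\Delta_2\Bigr),$$
where
$$\mathrm{cost}(x,y)=\mathbf 1^T(e^++e^-)-\bigl(y(D')-\beta/2\bigr)\mathbf 1^Tr.$$
Both $U$ and $V$ are $O(1/K)$ at every profile.

Let $\tilde x$ and $\tilde y$ be obtained from $x$ and $y$ by multiplying all non-detector entries by $\lambda$. With $G$ a random $n\times n$ sign matrix, define
$$\begin{aligned}x^T\bar Ay&=\ \ \,\tilde x^TG\tilde y-\tau\,x(D)+\delta\,x(D)\,y(J)+U(x,y),\\ x^T\bar By&=-\tilde x^TG\tilde y-\tau\,y(D')-\delta\,y(J)+V(x,y).\end{aligned}\tag{6}$$
The right sides are affine in each player's strategy, so they define a game. Its payoffs lie in $[-2,2]$. Let $(A,B)$ be its perturbation by a $\sigma$-noise $(N,N')$.

**The random choices.** We assume the following for the rest of the section.

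- $G$ and $H$ are tame. The conclusion of Lemma 4 holds for $(G,D)$ and for $(-G^T,D')$, and that of Lemma 5 holds for $H$. The average of each row of $G$ over $D'$ and over its complement is at most $(\ln n)/\sqrt n$ in absolute value. The same holds for each column over $D$ and its complement.
- $N/\sigma$ and $N'/\sigma$ are tame, and their row and column averages are at most $(\ln n)/\sqrt n$ in absolute value.

By Section 4 and Hoeffding's inequality, the first item holds with probability $1-o(1)$. The second concerns only the noise, and holds with probability at least $1-1/n$.

### 5.2 Errors give profitable deviations

For a profile $(x,y)$, put
$$\hat z=[z],\qquad\hat r=[r],\qquad\hat\rho=\mathbf 1^T\hat r/m+x(D)/\beta.$$
Let $r^*=\mathbf 1$ if $y(D')>\beta/2$, and $r^*=0$ otherwise. The *error* of the profile is
$$\mathrm{Err}=\|\hat z-f(\hat z,\hat\rho)\|_1+\bigl|y(D')-\beta/2\bigr|\cdot\|\hat r-r^*\|_1.$$

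Noise can hide a profitable deviation to a single strategy. We therefore need deviations that are spread out.

**Lemma 6.** *Let $(x,y)$ be any profile with $\|\tilde y\|_{(k)}\le1$. There are strategies $x^*,y^*$ with all entries at most $5/n$ such that*
$$U(x^*,y)+V(x,y^*)-U(x,y)-V(x,y)\ \ge\ K^{-6}m^{-3/2}\,\mathrm{Err}-o(\phi_k).$$
*They use no detectors or dummies, and each spreads probability at least $1/2$ uniformly over the idle strategies.*

*Proof.* Let $\hat w=W\hat z+b+\hat\rho b'$. Let $x^*$ represent the six vectors
$$[\hat w],\quad\mathbf 1-[\hat w],\quad r^*,\quad\mathbf 1-r^*,\quad\max(\hat w-\mathbf 1,0),\quad\max(-\hat w,0),$$
uniformly within each block, with the remaining probability uniform on the idle rows. Since $\|\hat w\|_\infty\le K(3+1/\beta)$, every row in a block has probability $o(1/n)$. So $x^*$ has the required form.

Let $y^*$ give probability $1/2$ to the idle columns and $1/4$ to each family of checkers. In family $i$, it is uniform on $n'$ checkers whose signs agree with $H\Delta_i$. By Lemma 5,
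$$\Lambda V(x,y^*)\ge\tfrac1{80}\bigl(K^{-1}\|\Delta_1\|_2+K^{-3}\|\Delta_2\|_2\bigr).\tag{7}$$
At $x^*$ we have $\Delta_1=0$ and $z+e^+-e^-=\hat w$. Therefore
$$\Lambda\bigl(U(x^*,y)-U(x,y)-V(x,y)\bigr)=K^{-3}\eta_2^TH(w-\hat w)+\frac{\mathrm{cost}(x,y)-\mathrm{cost}(x^*,y)}{K^4\sqrt m}.\tag{8}$$

The entries of $z-\hat z$ and $r-\hat r$ are bounded by the absolute values of the corresponding entries of $\Delta_1$. The bounds on the rows and columns of $W$ imply that its operator norm is at most $K$. Hence
$$\|w-\hat w\|_2\le2K\|\Delta_1\|_2,\qquad\|w-\hat w\|_1\le K\Lambda.$$
Also $\|\lambda\eta_2\|_{(k)}\le\|\tilde y\|_{(k)}\le1$. By Lemma 3(b) and $K\ge n^\gamma$, the first term on the right of (8) has absolute value
$$o(\Lambda\phi_k)+o(K^{-1}\|\Delta_1\|_2).\tag{9}$$

For the second term, the identity $e^+-e^-=\Delta_2+w-z$ gives
$$\mathbf 1^T(e^++e^-)\ge\|\hat z-\hat w\|_1-\sqrt m\,\bigl(3K\|\Delta_1\|_2+\|\Delta_2\|_2\bigr).$$
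Because $\hat z\in[0,1]^m$,
$$\|\hat z-\hat w\|_1=\|\hat z-[\hat w]\|_1+\|[\hat w]-\hat w\|_1.$$
Here $[\hat w]=f(\hat z,\hat\rho)$, and the last term is the value of $\mathbf 1^T(e^++e^-)$ at $x^*$. By the choice of $r^*$,
$$\bigl(y(D')-\beta/2\bigr)\mathbf 1^T(r^*-r)\ge\bigl|y(D')-\beta/2\bigr|\,\|\hat r-r^*\|_1-\sqrt m\,\|\Delta_1\|_2.$$
So the second term of (8) is at least
$$\frac{\mathrm{Err}}{K^4\sqrt m}-4K^{-3}\|\Delta_1\|_2-K^{-4}\|\Delta_2\|_2.\tag{10}$$

The right side of (7) absorbs all the terms in (9) and (10) that involve $\Delta_1$ or $\Delta_2$. Add (7) and (8), and divide by $\Lambda$. ∎

### 5.3 Calm profiles simulate the network

Fix a row $i_0$ and a column $j_0$, called *exempt*.

**Definition 4.** A profile $(x,y)$ is a *near-equilibrium* if there are *bonus* vectors $u,v$ with $\|u\|_\infty,\|v\|_\infty\le20\tau$ such that every non-exempt row in use maximizes $Ay+u$, and every non-exempt column in use maximizes $B^Tx+v$. A profile is *calm* if $x(D)$, $y(D')$, $x_{i_0}$ and $y_{j_0}$ are all at most $\beta$.

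**Lemma 7.**

*(a) Every calm near-equilibrium, and every Nash equilibrium, has $\mathrm{Err}\le m/K^2$ and $x_{i_0},y_{j_0}=o(1)$.*

*(b) Every Nash equilibrium has $x(D)+y(D')\le\beta/20$.*

*(c) A near-equilibrium whose bonuses satisfy $u=2\tau\mathbf 1_D+o(\tau)$ and $v=-16\tau\mathbf 1_J+o(\tau)$ entrywise is not calm.*

*Proof.* We treat two cases together. For a calm near-equilibrium, put $h=x_{i_0}$ and $h'=y_{j_0}$. For a Nash equilibrium, put $h=h'=0$ and $u=v=0$. Obtain $x^\circ$ and $y^\circ$ by removing probability $h$ and $h'$ from the exempt strategies.

Let $k$ be the largest integer up to $k_0$ such that $\|\tilde x\|_{(k)},\|\tilde y\|_{(k)}\le1$. It exists because $k=1$ qualifies. Then $\lambda x$ and $\lambda y$ have $(k)$-norm at most 1, and
$$h,h'\le\phi_k/\lambda.\tag{11}$$

Take $x^*,y^*$ from Lemma 6. Let $x'$ be either $x^*$, or the result of moving probability $1/2$ uniformly from the idle rows to a distribution $\pi$ on $D$ with $\|\pi\|_{(k)}\le1$. Write $x'_D$ for the part of $x'$ on $D$, which is $0$ or $\pi/2$. Choose $y'$ and define $y'_{D'}$ in the same way. Both $x'$ and $y'$ have $(k)$-norm at most 1. Also $U(x',y)=U(x^*,y)$ and $V(x,y')=V(x,y^*)$.

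The best-response conditions give
$$\bigl((1-h)x'-x^\circ\bigr)^T(Ay+u)+\bigl((1-h')y'-y^\circ\bigr)^T(B^Tx+v)\le0.$$
We expand this inequality using (6).

- *The exempt strategies.* Apart from the terms in $G$, all payoffs, including noise and bonuses, are $O(\delta)$. In those payoffs we may replace the two vectors above by $x'-x$ and $y'-y$. By (11), the change is $O(\lambda\phi_k)$.
- *The noise.* By Lemma 3(a), it contributes $O(\sigma\phi_k/\lambda^2)=O(\lambda\phi_k)$.
- *The dummies.* They contribute $\delta\,y(J)\bigl(1+x'(D)-x(D)\bigr)\ge0$.
- *The terms in $U$ and $V$.* Lemma 6 bounds them from below.
- *The terms in $G$ from $x'$ and $y'$.* The non-detector parts carry a factor $\lambda$, so they contribute $O(\lambda\phi_k)$ by Lemma 3(a).
- *The terms in $G$ from $x^\circ$ and $y^\circ$.* At a Nash equilibrium they cancel. At a calm profile $\|\tilde x\|_1,\|\tilde y\|_1\le2\beta$, so they are $O(\sqrt\beta\,\phi_k)$ by Lemma 3(a).

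We obtain
$$\begin{aligned}&(1-h)\,(x'_D)^TG\tilde y-(1-h')\,\tilde x^TGy'_{D'}\\&\quad+\tau\bigl(x(D)-x'(D)\bigr)+\tau\bigl(y(D')-y'(D')\bigr)\\&\quad+(x'-x)^Tu+(y'-y)^Tv+K^{-6}m^{-3/2}\,\mathrm{Err}\ \le\ \xi\,\phi_k,\end{aligned}\tag{12}$$
where $\xi=O(\alpha^2)$ at a calm near-equilibrium and $\xi=O(\alpha^6)$ at a Nash equilibrium.

We first show that $k=k_0$. Otherwise one of $\tilde x,\tilde y$ has $(k+1)$-norm greater than 1. Suppose it is $\tilde y$; the other case is symmetric. Lemma 4 provides $\pi$ with $\pi^TG\tilde y\ge c_0\phi_{k+1}\ge c_0\phi_k/2$. Use this $\pi$ in $x'$, and take $y'=y^*$. The terms of (12) involving $\tau$, $u$ and $v$ are $O(\tau)=O(\alpha\phi_k)$. So (12) gives $c_0/8\le O(\alpha)$, which is false for small $\alpha$.

Hence $k=k_0$, and every entry of $x$ and $y$ is at most $\phi_{k_0}/\lambda=o(1)$. Now take $x'=x^*$ and $y'=y^*$ in (12). This gives
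$$\mathrm{Err}\le K^6m^{3/2}\phi_{k_0}\le m\sqrt{L_1}\,K^{-5/2}\le m/K^2,$$
which proves (a).

At a Nash equilibrium, the same choice gives $\tau\bigl(x(D)+y(D')\bigr)=O(\alpha^6\phi_{k_0})$. So $x(D)+y(D')=O(\alpha^5)\le\beta/20$. This proves (b).

For (c), suppose that the profile is calm. Let $\pi$ be uniform on $D$, and take $y'=y^*$. The bound on the column averages of $G$ gives $|\pi^TG\tilde y|\le(\ln n)/\sqrt n=o(\tau)$. Since $y'(J)=0$, we have $(y'-y)^Tv\ge-o(\tau)$. So (12) gives
$$\tau\bigl(1/2-x(D)\bigr)-o(\tau)\le O(\alpha^2\phi_{k_0}).$$
This contradicts $\tau\ge\alpha\phi_{k_0}$ for small $\alpha$. ∎

**Proposition 1.** *Consider a continuous path of near-equilibria that starts at a profile that is not calm and ends at a Nash equilibrium. Along some suffix of the path, $(\hat z,\hat\rho)$ is a run of the network.*

*Proof.* The quantity $\max(x(D),y(D'),x_{i_0},y_{j_0})$ starts above $\beta$. By Lemma 7(a,b), it ends below $\beta$. Take the suffix that begins when it last equals $\beta$. All profiles on this suffix are calm, so $(\hat z,\hat\rho)$ is consistent by Lemma 7(a).

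At the start of the suffix the exempt probabilities are $o(1)$, so $x(D)=\beta$ or $y(D')=\beta$. In the first case $\hat\rho\ge1$. In the second case $r^*=\mathbf 1$, and the bound on Err gives $\hat\rho\ge1-o(1)$.

At the end, Lemma 7(b) gives $r^*=0$ and $|y(D')-\beta/2|\ge\beta/3$. The bound on Err then gives $\hat\rho\le1/20+o(1)$. ∎

## 6 From Perturbed Games to Lemke-Howson and Linear Tracing

**Theorem 3.** *There is a constant $\sigma_0>0$ such that for every $\varepsilon>0$ there are $c_\varepsilon>0$ and a randomized algorithm with the following behavior. Given a large integer $n$ and an OEOTL instance $I$ of size at most $n^{c_\varepsilon}$, it outputs in time polynomial in $n$ an $n\times n$ game with payoffs in $[-1,1]$. With probability $1-o(1)$, this game has the following property.*

*Perturb it by any $\sigma_0$-noise. Then, with probability at least $1-1/n$, every Lemke-Howson path, every dominant-strategy tracing path and every uniform-prior tracing path*

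*(i) ends at an equilibrium from which the solution of $I$ can be computed in polynomial time, and*

*(ii) cannot consist of fewer than $2^{n^{1-\varepsilon}}$ line segments.*

*Proof.* Choose $d\ge2$ with $d/(d+19a)>1-\varepsilon$, and put $\gamma=1/(d+19a)$ and $c_\varepsilon=\gamma/2$. Let $\ell$ be the largest power of two up to $n^\gamma$. Theorem 2 gives a network with $m=\ell^{d+a}$ and $K=\ell^a$, and these satisfy (5). Output the game (6) with its payoffs halved, and put $\sigma_0=\sigma/2$. Halving both the game and the noise changes none of the paths, apart from the parameter $t$, so we work with $(A,B)$ from Section 5.

We check that Proposition 1 applies to each kind of path.

For a Lemke-Howson path, make the dropped strategy exempt, together with any strategy of the other player. The path consists of near-equilibria with zero bonuses. Its first profile is not calm, because the dropped strategy has probability 1. The same reasoning applies to a dominant-strategy tracing path, with the two first strategies exempt.

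On a uniform-prior tracing path, choose the exempt strategies arbitrarily. A profile with $t>0$ is an equilibrium with bonuses $\kappa A\mathbf 1/n$ and $\kappa B^T\mathbf 1/n$, where $\kappa=(1-t)/t$. By (6) and the bounds on row and column averages,
$$A\mathbf 1/n=(\delta/8)\,\mathbf 1_D+o(1),\qquad B^T\mathbf 1/n=-\delta\,\mathbf 1_J+o(1).$$
Keep the part of the path that begins when $\kappa$ last equals $16\tau/\delta$. On this part the bonuses are at most $20\tau$, so its profiles are near-equilibria. Its first profile is not calm, by Lemma 7(c).

In each case, a suffix of the path gives a run. Statement (i) follows from Theorem 2(i). On a line segment of profiles, $\hat z=[z]$ is piecewise linear with at most $m+1$ pieces. By Theorem 2(ii), the path has at least $2^{s-1}/(m+1)$ segments, where $s=(\ell/2)^d\ge4^{-d}n^{d/(d+19a)}$. This exceeds $2^{n^{1-\varepsilon}}$ for large $n$. ∎

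**Corollary 1.** *Consider any $\sigma_0$-noise, or independent centered Gaussian noise of standard deviation at most $\sigma_0/(3\sqrt{\ln n})$. The smoothed number of Lemke-Howson pivots is $2^{n^{1-o(1)}}$, even if the dropped label is chosen optimally after the noise is drawn.*

*Proof.* Only the Gaussian case needs comment. With probability $1-o(1)$, all noise entries lie in $[-\sigma_0,\sigma_0]$. Conditioned on that event, they form a $\sigma_0$-noise. ∎

**Corollary 2.** *Fix a $\sigma_0$-noise with rational entries that can be sampled in polynomial time. Computing the endpoint of a path of any of the three kinds, with probability at least $1/2$ over the noise for every game with payoffs in $[-1,1]$, is PSPACE-hard under randomized reductions.*

*Proof.* Combine Theorem 1 with Theorem 3(i). ∎

## 7 From Equilibrium Selection to Finding Any Equilibrium

Lemma 7(a) applies to every equilibrium of the perturbed game, and to every network. It can therefore be combined with a hardness result for *generalized circuits* [1, 4]. These are systems of constraints on values in $[0,1]$, given by possibly cyclic gates of fan-in at most two. The gates are constants, scaling, copying, truncated addition and subtraction, comparison, and Boolean operations.

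The following statement was conjectured by Babichenko, Papadimitriou and Rubinstein [1], and is the main theorem of the preprint [14].

**Theorem 4** ([14]). *There are constants $\epsilon_0,\delta_0>0$ and a polynomial-time reduction from END OF THE LINE instances of length $L$ to generalized circuits of length $L(\log L)^{O(1)}$ with the following property. A solution of the instance can be recovered in polynomial time from any rational assignment of polynomial length that $\epsilon_0$-satisfies all but a $\delta_0$ fraction of the gates.*

Golowich [9] uses the same conjecture to study the fine-grained complexity of approximate equilibria. For perturbed games we obtain the following.

**Theorem 5.** *Fix a noise as in Corollary 2, and let $0<\varepsilon<1$. Suppose that an algorithm runs in time $2^{n^{1-\varepsilon}}$ and, for every $n\times n$ game with payoffs in $[-1,1]$, finds an equilibrium of the perturbed game with probability at least $1/2$. Then END OF THE LINE can be solved in randomized time $2^{O(L^{1-\varepsilon/2})}$.*

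*Proof.* Apply Theorem 4, and let the resulting circuit have $M$ gates. We may assume that $M$ is large. Implement each gate by $O(1)$ truncated affine gates with coefficients $O(1)$. Its constraint is then $\epsilon_0$-satisfied whenever the values of those gates are within a suitable constant of their targets.

Replace each truncated affine gate by as many copies as it has readers, and at least one. Let the readers use the average of the copies. The resulting network has $m=O(M)$ gates, has $b'=0$, and has row and column norms $O(1)$.

Regard it as an $(m,K)$-network with $K=\lceil m^{\varepsilon/40}\rceil$, and take $n=K^{18}m$. Construct the halved game (6), perturb it, and run the algorithm. By Lemma 7(a), an equilibrium gives gate values with total error $o(M)$. This remains true after rounding to $O(\log m)$ bits. The averages of the copies therefore violate only $o(M)$ constraints, and Theorem 4 recovers a solution. Finally, $n^{1-\varepsilon}=O(L^{1-\varepsilon/2})$. ∎

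## 8 Discussion and Open Problems

Our lower bound stops short of $2^{\Omega(n)}$. To close the gap by this method, one would need a network of $m$ gates with bounded row and column norms that counts to $2^{\Omega(m)}$ while a constant fraction of its gates are faulty. We do not know whether such a network exists.

The constant $\sigma_0$ is small, and the proof uses the boundedness of the noise in Lemma 3. Does Theorem 3 hold for Gaussian noise of constant variance, or for uniform noise of any constant magnitude? At the far end of this range, games with independent Gaussian or uniform payoffs have equilibria of small support with high probability [2]. Our method says nothing about the length of the Lemke-Howson paths in those games.
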